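# Existence in the large for two-dimensional inverse scattering at fixed energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask which functions are scattering amplitudes of the two-dimensional Schrödinger equation at a fixed positive energy. Unitarity and reciprocity are necessary, and since 1986 they have been known to be sufficient for amplitudes of small norm. We remove the smallness assumption. Every smooth, unitary, reciprocal function whose Faddeev determinant has no zero of infinite order is the scattering amplitude of a smooth real potential decaying like $|x|^{-3/2}$. The condition on the determinant holds on an open dense set and allows real exceptional points. Without this condition, every smooth, unitary, reciprocal function is a limit of amplitudes of smooth compactly supported potentials.

## 1. Introduction

This paper concerns the Schrödinger equation in the plane at one positive energy,
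$$(-\Delta+v)\psi=E\psi,\qquad x\in\mathbb R^2,\quad E>0,\tag{1.1}$$
with a potential such that
$$v=\bar v,\qquad |v(x)|\le \mathrm{const}\,(1+|x|)^{-1-\varepsilon}\quad\text{for some }\varepsilon>0.\tag{1.2}$$
When $v$ decreases rapidly, the scattering amplitude $f(k,l)$, $k^2=l^2=E$, is read off from the solutions
$$\psi^+(x,k)=e^{ikx}-i\pi\sqrt{2\pi}\,e^{-i\pi/4}\frac{e^{i|k||x|}}{\sqrt{|k||x|}}\,f\Big(k,|k|\frac{x}{|x|}\Big)+o(|x|^{-1/2}).\tag{1.3}$$
Put $k(t)=\sqrt E(\cos t,\sin t)$ for $t\in\mathbb T=\mathbb R/2\pi\mathbb Z$. The scattering matrix is the operator
$$(Sg)(\theta)=g(\theta)-i\pi\int_{\mathbb T}f(k(t),k(\theta))\,g(t)\,dt\tag{1.4}$$
on $L^2(\mathbb T)$. Under (1.2) alone, $S$ is still defined (see subsection 2.1), and (1.4) serves as the definition of $f$. Every amplitude satisfies unitarity and reciprocity:
$$S^*S=SS^*=I,\qquad f(k,l)=f(-l,-k).\tag{1.5}$$

**Problem 1.1.** Given a smooth function $f$ satisfying (1.5), find a potential satisfying (1.2) whose scattering amplitude at energy $E$ is $f$.

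For radial potentials in three dimensions this existence question goes back to Newton [17]. In the plane it was approached through the non-local Riemann–Hilbert problem of Manakov [15], adapted to (1.1) by Grinevich and Novikov [9]. Novikov [18] proved that (1.5) is sufficient if the $L^2$ norm of $f$ is small; see also [7], [8], [10], [19].

For large $f$ the method meets two obstacles. The Riemann–Hilbert problem may fail to be solvable at some points $x$, and the potential then has poles. In addition, its data are singular when $f$ has real Faddeev exceptional points. To our knowledge, no existence theorem for general large amplitudes has been available.

Smallness has been removed from the companion questions of uniqueness and reconstruction for compactly supported potentials. Uniqueness is due to Bukhgeim [3]; see [5] for the boundary value problem with $L^p$ potentials, $p>1$. Lakshtanov, Novikov and Vainberg [14] found a Riemann–Hilbert problem which tolerates exceptional points and is generically solvable. These results start from data already known to come from a potential.

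Here we solve problem 1.1 with no restriction on the size of $f$, for all $f$ in an explicit open dense set; see theorem 3.1. Real exceptional points of any finite order are allowed. We also show that (1.5) describes exactly the closure of the set of amplitudes of compactly supported potentials; see theorem 3.2.

The construction has three steps, stated in section 4.

1. We build compactly supported potentials which reproduce $f$ with an error $O(N^{-\infty})$. They are very large, but the Wronskian flux of their solutions is only $O(N^c)$.
2. We tune finitely many parameters so that the approximate and the prescribed data differ by small triangular operators. This step handles the exceptional points.
3. These operators define an exact dressing of the approximate potential. Only the flux enters its denominator, so no poles appear.

Several ingredients come from earlier work. The dressing is an operator form of the Moutard transformation, in the spirit of [1], [9], [25]. Triangular factorization is the theory of Gohberg and Krein [6]. Removing crossings from a network by negative elements is an idea found in [13], [16], [20], and thin channels were used to produce non-local limits in [4]. The flux estimate uses the level set proof [2] of Wente's inequality [23].

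## 2. Preliminary results of direct scattering

Rescaling $x$, we assume from now on that $E=1$. We write $x=r(\cos\theta,\sin\theta)$.

### 2.1. Scattering matrix and real solutions

Let $v$ satisfy (1.2). For each $g\in L^2(\mathbb T)$, equation (1.1) has exactly one solution of the form
$$\psi=\frac1{2\sqrt r}\Big(a(\theta)e^{i(r-\pi/4)}+g(\theta+\pi)e^{-i(r-\pi/4)}\Big)+\psi',\qquad \frac1R\int_{|x|<R}|\psi'|^2dx\to0,\tag{2.1}$$
with $a\in L^2(\mathbb T)$, and $S=S(v)$ is defined by $a=Sg$; see [11, chapter 14] and [24]. For compactly supported $v$, this solution is $(8\pi)^{-1/2}\int\psi^+(x,k(t))g(t)\,dt$.

Put $(Cg)(\theta)=\overline{g(\theta+\pi)}$. Reciprocity means $CSC=S^*$. Let $\mathcal A$ be the set of unitary operators $S$ such that $CSC=S^*$ and $S-I$ has a smooth kernel. The $C^q$ norm of a kernel is denoted by $\|\cdot\|_q$.

For $S\in\mathcal A$, the map $SC$ is an antiunitary involution. Its fixed space
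$$\mathcal L=\{a\in L^2(\mathbb T):a=SCa\}$$
determines $S$. We have $L^2(\mathbb T)=\mathcal L\oplus i\mathcal L$, and $\int\bar aa'$ is real for $a,a'\in\mathcal L$. If $S=S(v)$, the real solutions (2.1) are the functions
$$\psi_a\sim r^{-1/2}\operatorname{Re}\big(a(\theta)e^{i(r-\pi/4)}\big),\qquad a\in\mathcal L.$$
We call $a$ the far field of $\psi_a$.

### 2.2. Faddeev determinant and transfer operator

Let $P_\theta$ be the restriction to the half circle $(\theta,\theta+\pi)$. For $S\in\mathcal A$ define the Fredholm determinant
$$d(\theta)=\det(P_\theta SP_\theta)\quad\text{on }L^2(\theta,\theta+\pi).\tag{2.2}$$
This is a smooth function of $\theta$. It is the determinant of Faddeev's equation for the boundary values of the generalized amplitude, and its zeros are the real exceptional points; see [19]. We shall use the condition
$$d\text{ has no zero of infinite order.}\tag{F}$$

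Let $\mathcal H$ be $L^2((0,\pi);\mathbb C)$ regarded as a real Hilbert space, so that kernels of operators on $\mathcal H$ are real $2\times2$ matrices. Put
$$J=-i,\qquad \omega(h,h')=(h,Jh')=\operatorname{Im}\int_0^\pi\bar hh',\qquad X^\dagger=J^{-1}X^TJ.$$
Let $\chi_\theta$ be multiplication by the indicator of $(0,\theta)$.

**Lemma 2.1.** *Let $S\in\mathcal A$ and $d(0)\ne0$. Every $h\in\mathcal H$ is the restriction of exactly one $a\in\mathcal L$. The transfer operator*
$$(Mh)(t)=\overline{a(t+\pi)},\qquad 0<t<\pi,$$
*satisfies $M^\dagger=M^{-1}$. The operator $m=M-I$ has a smooth kernel on $[0,\pi]^2$, which depends smoothly on $S$ in each $C^q$ norm.*

*If (F) holds and $Z$ is the finite set of zeros of $d$ in $[0,\pi]$, then for some integer $\nu\geq1$*
$$\|h\|\lesssim \operatorname{dist}(\theta,Z)^{-\nu}\,\|\chi_\theta Mh\|\qquad\text{whenever }h=\chi_\theta h.\tag{2.3}$$
*For empty $Z$ the distance is read as $1$.*

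*Proof.* Write $P=P_0$. If $a\in\mathcal L$ restricts to $h$, then $g=Ca$ equals $Ch$ on $(\pi,2\pi)$ and satisfies $PSg=h$. These two conditions determine $g$:
$$Mh=Pg=(PSP)^{-1}(h-PSCh).$$
Conversely, define $g$ in this way and put $a=Sg$. Since $SCa=Cg$, the function $Ca$ satisfies the same two conditions. Hence $Ca=g$ and $a\in\mathcal L$.

The formula for $M$ gives the assertions about $m$. The identity $\operatorname{Im}\int_{\mathbb T}\bar aa'=0$ says that $M$ preserves $\omega$. Being Fredholm of index zero, $M$ is then invertible.

For $a\in\mathcal L$ and $g=Ca$ we have $\|(I-P_\theta)g\|=\|P_\theta a\|$, so that $\|P_\theta SP_\theta g\|\le2\|P_\theta a\|$. As $\|(P_\theta SP_\theta)^{-1}\|\lesssim|d(\theta)|^{-1}$, we obtain $\|a\|\lesssim|d(\theta)|^{-1}\|P_\theta a\|$. If $h=\chi_\theta h$, then $\|P_\theta a\|=\|\chi_\theta Mh\|$, and (2.3) follows. ∎

Let $\mathcal K^q$ be the Banach algebra of integral operators on $\mathcal H$ whose kernels $\kappa(\theta,t)$ are $C^q$ on each of the two closed triangles $t\le\theta$ and $t\ge\theta$. It is the direct sum of the subalgebras $\mathcal K^q_-$ of lower kernels, supported in $t\le\theta$, and $\mathcal K_+^q$ of upper kernels. We write $\kappa=\kappa_-+\kappa_+$.

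By the inverse function theorem, every operator close to $I$ in $I+\mathcal K^q$ factors as $LU$, with $L\in I+\mathcal K^q_-$ and $U\in I+\mathcal K^q_+$ close to $I$. The factors depend smoothly on the operator.

### 2.3. The flux form

Let $v\in C_c^\infty(\mathbb R^2)$ be real, and put $*d\psi=\psi_{x_1}dx_2-\psi_{x_2}dx_1$. For smooth $a,a'\in\mathcal L$, the right-hand side of
$$d\,\Omega(x)(a,a')=\psi_{a'}*d\psi_a-\psi_a*d\psi_{a'}\tag{2.4}$$
is a closed form, so (2.4) defines $\Omega$ up to a constant. At infinity, $\partial_r\Omega=O(r^{-2})$ and $\partial_\theta\Omega=\operatorname{Im}\bar aa'+O(r^{-1})$. We fix the constant by requiring
$$\lim_{r\to\infty}\Omega(x)(a,a')=\Omega_\infty(\theta)(a,a'):=\operatorname{Im}\int_\pi^\theta\bar aa'.\tag{2.5}$$
We call the antisymmetric form $\Omega(x)$ the flux form of $v$. If its norm on $\mathcal L$ is bounded uniformly in $x$, then (2.5) extends by density to all $a,a'\in\mathcal L$.

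## 3. Main results

**Theorem 3.1.** *Let $E>0$, and let $f$ be a smooth function satisfying (1.5) and (F). Then there is a real potential $v\in C^\infty(\mathbb R^2)$ with*
$$|v(x)|\le\mathrm{const}\,(1+|x|)^{-3/2}$$
*whose scattering amplitude at energy $E$ is $f$. The functions satisfying (F) form an open dense subset, in the $C^\infty$ topology, of the smooth functions satisfying (1.5).*

**Theorem 3.2.** *A smooth function $f$ is a $C^\infty$ limit of scattering amplitudes at energy $E$ of real potentials in $C_c^\infty(\mathbb R^2)$ if and only if it satisfies (1.5).*

**Remark 3.1.** If $f$ is real-analytic, condition (F) only says that $d\not\equiv0$. This applies whenever finitely many partial waves are scattered. If the spectrum of $S$ lies in an open half circle, then the numerical range of $S$ avoids $0$, and $d$ has no zeros.

**Remark 3.2.** Real exceptional points occur in very simple examples. Let $S$ multiply $1$ by $e^{2i\delta_1}$, multiply $\cos\theta$ by $e^{2i\delta_2}$, and fix the orthogonal complement of these two functions. Then
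$$d(\theta)=e^{i(\delta_1+\delta_2)}\Big(\cos\delta_1\cos\delta_2+\frac8{\pi^2}\sin\delta_1\sin\delta_2\sin^2\theta\Big).$$
For $\delta_1=-\delta_2=\pi/3$ there are four simple zeros, and theorem 3.1 applies.

**Remark 3.3.** We do not decide problem 1.1 when (F) fails, as it does in the last example for $\delta_1=\pi/2$, $\delta_2=0$. Nor do we claim that the decay rate is optimal. Uniqueness cannot be expected in this class, because of the transparent potentials of [10].

## 4. The three steps of the construction

**Proposition 4.1.** *Let $S^\mu\in\mathcal A$ depend smoothly on a finite-dimensional parameter $\mu$ near $0$, and fix $q$. There are $c>0$ and positive numbers $\varepsilon_N=O(N^{-\infty})$ with the following property. For large $N$ and $|\mu|\le N^{-c}$ there are real potentials $v_{N,\mu}\in C_c^\infty(\mathbb R^2)$ such that $S(v_{N,\mu})$ is continuous in $\mu$ and*
$$\|S(v_{N,\mu})-S^\mu\|_q\le\varepsilon_N,\qquad\sup_x\|\Omega(x)\|\le N^c,\tag{4.1}$$
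*where $\Omega$ is the flux form of $v_{N,\mu}$.*

**Proposition 4.2.** *Let $S\in\mathcal A$ satisfy (F) and $d(0)d(\pi)\neq0$, and let $M$ be its transfer operator. There are an integer $q$, a constant $C_1$ and a smooth finite-dimensional family $S^\mu\in\mathcal A$ with $S^0=S$, with the following property.*

*Let $\varepsilon$ be small. Let $\widetilde S^\mu\in\mathcal A$ be defined and $C^q$-continuous for $|\mu|\le C_1\varepsilon$, with $\|\widetilde S^\mu-S^\mu\|_q\le\varepsilon$. Then, for some such $\mu$, the transfer operator $\widetilde M$ of $\widetilde S^\mu$ satisfies*
$$T_-\widetilde M=MT_+,\qquad T_\pm\in I+\mathcal K^2_\pm,\tag{4.2}$$
*with $\|T_\pm-I\|_{\mathcal K^2}=O(\varepsilon)$.*

**Proposition 4.3.** *Let $S\in\mathcal A$, and let $\tilde v\in C_c^\infty(\mathbb R^2)$ be real. Assume that the determinants (2.2) of $S$ and $S(\tilde v)$ do not vanish at $0$, and that their transfer operators $M,\widetilde M$ satisfy (4.2) with $T_\pm$ close to $I$. Regard the flux form $\Omega(x)$ of $\tilde v$ as an operator on $\mathcal H$ by means of lemma 2.1, and put*
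$$B=\big(T_+^{-1}(T_+^{-1})^\dagger-I\big)J.\tag{4.3}$$
*Suppose that $\Omega$ is uniformly bounded and $\sup_x\|B\Omega(x)\|\le1/2$. Then $S=S(v)$ for a smooth real potential $v=O(|x|^{-3/2})$.*

These propositions are proved in sections 5, 6 and 7, respectively.

We shall also use logarithms. The spectrum of $S\in\mathcal A$ accumulates only at $1$, and $C$ preserves each eigenspace. Hence $S=e^{i\Theta}$, where $\Theta$ is self-adjoint, has a smooth kernel, and commutes with $C$. Locally $\Theta$ depends smoothly on $S$. Let $\Pi_N$ be the projection onto the Fourier modes $|n|\le N$. Then
$$S_N=\exp(i\Pi_N\Theta\Pi_N)\in\mathcal A,\qquad\|S_N-S\|_q=O(N^{-\infty})\quad\text{for every }q.\tag{4.4}$$

*Proof of theorems 3.1 and 3.2.* Theorem 3.2 follows from proposition 4.1 and the fact that (1.5) is a closed condition.

Let $S$ satisfy (F). After a rotation, $d(0)d(\pi)\ne0$. Take $q$ and $S^\mu$ from proposition 4.2, and apply proposition 4.1 to this family. For large $N$ we have $C_1\varepsilon_N\le N^{-c}$. Thus (4.2) holds for some $\tilde v=v_{N,\mu}$, with $\|B\|=O(\varepsilon_N)$. Then
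$$\sup_x\|B\Omega(x)\|=O(\varepsilon_NN^c)\to0,$$
and proposition 4.3 gives the required potential.

Condition (F) is open by compactness of $\mathbb T$. For density, consider the operators $\exp(is\Pi_N\Theta\Pi_N)$, $s\in\mathbb R$. Their determinant is real-analytic in $(s,\theta)$ and equals $1$ for $s=0$. It therefore satisfies (F) for some $s$ arbitrarily close to $1$. ∎

## 5. Proof of proposition 4.1

A quantity is called *moderate* if it is bounded by a fixed power of $N$, uniformly in $\mu$. Let $S'$ be the truncation (4.4) of $S^\mu$, and let $\mathbb B=\{|x|<N\}$. Fourier modes with $|n|\le N_1:=4N$ are called *low*, and the others *high*.

### 5.1. Reduction to a circle

We look for a potential of the form
$$v=1+\frac\varkappa\gamma+\frac{\Delta\sqrt\gamma}{\sqrt\gamma},$$
where $\gamma>0$ and $\varkappa$ are smooth and real, with $\gamma=1$ and $\varkappa=-1$ outside a compact subset of $\mathbb B$. The substitution $\psi=\sqrt\gamma\,u$ turns (1.1) into $-\operatorname{div}\gamma\nabla u+\varkappa u=0$.

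Let $H_n(r)$ be the Hankel function of the first kind. We abbreviate $H_n=H_n(N)$, $J_n=J_n(N)$ and $\lambda_n=NH_n'(N)/H_n(N)$. By Nicholson's formula [22, §13.73–13.74], $|H_n(r)|$ increases with $|n|$, and $r|H_n(r)|^2$ decreases with $r$ for $n\ne0$. The recurrence relations and the Wronskian identity then give
$$|\lambda_n+|n||\le N\ \ (n\ne0),\qquad|\lambda_0|\lesssim N,\qquad\operatorname{Im}\lambda_n=\frac2{\pi|H_n|^2}.\tag{5.1}$$
In addition, $|H_n|\gtrsim N^{-1/2}$ for all $n$, and
$$|H_n|\lesssim1\ \ (|n|\le N),\qquad|J_nH_n|\le1\ \ (|n|>N),\qquad|H_n|^{-1}\lesssim2^{-|n|}\ \ (|n|>N_1).\tag{5.2}$$
The first bound follows from $H_N(N)=O(N^{-1/3})$. The second follows from $J_nH_n(\lambda_n-NJ_n'/J_n)=2i/\pi$ and $J_n'/J_n>0$. The third follows from the Wronskian identity and $|J_n|\le(eN/2|n|)^{|n|}$.

Outside $\mathbb B$ write
$$u=\tfrac12\sum_n\big(y_n^+H_n(r)+y_n^-\overline{H_n(r)}\big)e^{in\theta}.$$
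Then $y^+=Sy^-$, up to a conjugation by $\operatorname{diag}(i^n)$ which we suppress. Let $\langle u,w\rangle=\sum u_n\bar w_n$ be the pairing of traces on $\partial\mathbb B$. The scattering problem reads
$$\frac1{2\pi}\int_{\mathbb B}(\gamma\nabla u\cdot\nabla\bar w+\varkappa u\bar w)-\langle\lambda u,w\rangle=\langle F,w\rangle\quad\text{for all }w\in H^1(\mathbb B),\tag{5.3}$$
with $F_n=-2iy_n^-/(\pi H_n)$. Let $G$ be the map $F\mapsto u|_{\partial\mathbb B}$, and let $H=\operatorname{diag}(H_n)$. Then
$$S=-\bar HH^{-1}-\frac{4i}\pi H^{-1}GH^{-1}.\tag{5.4}$$

Define $G'$ on the low modes by (5.4) with $S'$ in place of $S$. For $N<|n|\le N_1$ it is diagonal, with entries $i\pi J_nH_n/2$. Hence $\|G'\|\lesssim1$ by (5.2). The Cauchy data $(u,N\partial_ru)$ of the low-mode exterior solutions with $y^+=S'y^-$ form the space
$$\Lambda=\{(G'F,\ \lambda G'F+F):F\text{ low}\}.\tag{5.5}$$
By (1.5), $\Lambda$ is the complexification of a real Lagrangian subspace.

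### 5.2. Electrodes

Let $N_2=KN_1$, where $K$ is a large fixed integer. The *electrodes* are the arcs $|\theta-\theta_j|\le\pi/(2N_2)$ of $\partial\mathbb B$, where $\theta_j=2\pi j/N_2$. Let $X$ be the space of functions $g\in H^{1/2}(\partial\mathbb B)$ which are equal to a constant $V_j$ on each electrode. Vectors $V\in\mathbb C^{N_2}$ carry the norm $|V|^2=N_2^{-1}\sum|V_j|^2$.

We first study a model problem. It is (5.3) on $X$, with the integral replaced by a quadratic form in $V$ and in additional variables. For the moment we also replace $\lambda_n$ by $\operatorname{Re}\lambda_n$ for high $n$. Note that $-\operatorname{Re}\lambda_n\asymp|n|$ for these $n$.

Rotation by $2\pi/N_2$ splits $X$ into sectors, with Fourier support in $n+N_2\mathbb Z$. A sector contains at most one low mode. For low $n$, let $q_n(u,V)$ be the minimum of
$$-\sum_{n'\ne n}\operatorname{Re}\lambda_{n'}|g_{n'}|^2$$
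over $g$ in the sector of $n$ with $g_n=u$ and $V_j=Ve^{in\theta_j}$. By reflection and conjugation,
$$q_n(u,V)=a_n|u|^2-2b_n\operatorname{Re}(u\bar V)+c_n|V|^2,$$
with real coefficients which are even in $n$.

The competitors have the form $e^{in\theta}p(N_2\theta)$, where $p$ is periodic with mean $u$ and $p(s)=Ve^{-ins/N_2}$ for $|s|\le\pi/2$. Their energy is $\lesssim N_2\|p-u\|_{C^1}^2$. Therefore $a_n,c_n\lesssim N_2$ and $q_n(1,1)\lesssim N_2/K^2$. On the other hand $c_n\gtrsim N_2$, because a competitor for $(u,V)=(0,1)$ has modulus $1$ on half of the circle and contains only frequencies of modulus at least $N_2/2$. For large $K$ we obtain
$$2b_n=a_n+c_n-q_n(1,1)\asymp N_2.$$

Suppose that $F$ is low, and let $W$ be the current that the quadratic form draws from the electrodes. In the low sectors the model problem becomes
$$h:=\lambda u+F=au-bV,\qquad W=bu-cV.\tag{5.6}$$
The map $(u,h)\mapsto(V,W)$ is real and symplectic. It and its inverse are moderate. It carries $\Lambda$ to a Lagrangian subspace $\Lambda^\sharp$.

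In a suitable real orthonormal basis, $\Lambda^\sharp$ is a direct sum of lines $V=W\cot\phi_j$. For $\mu=0$, choose $z\in[1,2]$ at distance $\gtrsim1/N_1$ from all the numbers $\cot\phi_j$. Then
$$\Lambda^\sharp=\{(V,W):W=\mathsf N(V-zW)\},$$
where $\mathsf N$ is real, symmetric and moderate. By (5.5), $\Lambda^\sharp$ is Lipschitz in $\mu$ with a moderate constant. So the same $z$ serves for all $|\mu|\le N^{-c}$ if $c$ is large, and $\mathsf N$ is continuous in $\mu$. Extend $\mathsf N$ by zero to the other sectors, and take as the quadratic form
$$z^{-1}|V-Y|^2+(\mathsf NY,Y),\qquad Y\in\mathbb C^{N_2}.\tag{5.7}$$
Stationarity in $Y$ says that $W=(V-Y)/z=\mathsf NY$. Thus $(u,h)\in\Lambda$, which means $u=G'F$.

Now let $F\in H^{-1/2}$ be arbitrary. The sectors without a low mode draw no current, and their problem is coercive. In the low sectors, first solve the coercive problem on the subspace $u=V=0$. What remains is (5.6) with additional moderate sources. Hence $(u,h)$ differs from an element of $\Lambda$ by a moderate vector, and (5.5) determines $u$ with a moderate bound. So the model problem is uniquely solvable, and the map $F\mapsto(g,V,Y)$ is moderate.

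Restoring $\operatorname{Im}\lambda_n$ for high $n$ is a perturbation of norm $O(4^{-N_1})$. The model problem therefore remains uniquely solvable with moderate bounds, and the low block of its operator $G$ differs from $G'$ by an exponentially small amount. By (5.2) and (5.4), an entry of $S-S'$ with a high index is at most a moderate multiple of $2^{-\max(|n|,|n'|)}$. Consequently, the scattering matrix of the model differs from $S'$ by $O(N^{-\infty})$ in $C^q$.

### 5.3. A planar circuit

By a *circuit* we mean a finite graph drawn in $\overline{\mathbb B}$ without crossings, with one boundary node on each electrode, together with a form
$$\sum_{e=ij}c_e|V_i-V_j|^2+\sum_id_i|V_i|^2,\qquad c_e>0,\quad d_i\in\mathbb R.\tag{5.8}$$
Equivalently, it is a real symmetric matrix with an arbitrary diagonal, whose off-diagonal entries are negative on the edges and zero elsewhere.

We replace (5.7) by a circuit. Place the nodes $Y_j$ on an inner circle, join each to its electrode, and join each pair by a chord, with no three chords through one point. Then apply the following three operations. Each adds nodes whose elimination restores the previous matrix, after a correction of its diagonal.

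1. *Subdivision.* Replace an edge with entry $w$ by a path through $4l$ new nodes. These have zero diagonal entries, and the entries along the path are $1,\dots,1,w$. If $V_i,V_j$ are the end values, the new nodes take the values $\pm V_i$ and $\pm wV_j$. In this way we arrange that every edge is crossed at most once.

2. *Removal of a crossing.* Let the edges $13$ and $24$, with entries $w$ and $w'$, cross. Replace them by a node with diagonal entry $1$, joined to $1,2,3,4$ with entries $(s_1,s_2,s_3,s_4)=(1,1,-w,-w')$. Its elimination contributes $-s_is_j$ to each pair. Cancel the contributions to $12,23,34,41$ by four edges drawn alongside the old ones.

3. *Correction of signs.* Let $w_0$ be a moderate constant exceeding the moduli of all entries. Replace an edge with entry $w$ by an edge with entry $w-w_0$, in parallel with a path with entries $-1,-w_0$ through a node with diagonal entry $-1$.

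The resulting graph does not depend on $\mu$, and the coefficients in (5.8) are continuous in $\mu$. The number of nodes, the coefficients, and the map from $(V,Y)$ to the new node values are all moderate. In particular, for $\|F\|_{H^{-1/2}}\le1$ the positive energy $\sum c_e|V_i-V_j|^2$ of the solution is moderate.

### 5.4. From the circuit to a potential

Here $N$ is fixed. Thicken the nodes to disjoint Lipschitz islands, the boundary islands meeting $\partial\mathbb B$ exactly in the electrodes. Thicken the edges to disjoint quadrilateral bridges.

On the bridge $e$ take $\gamma$ constant, such that the minimum of $(2\pi)^{-1}\int\gamma|\nabla u|^2$ with end values $0$ and $1$ is $c_e$. Put $\gamma=1/\delta$ on the islands and $\gamma=\delta$ on the rest of $\mathbb B$. Take $\varkappa$ constant with integral $2\pi d_i$ on island $i$, and zero elsewhere.

We claim that, as $\delta\to0$, problem (5.3) converges to the model problem. Put
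$$\|u\|_\delta^2=\frac1{2\pi}\int_{\mathbb B}\gamma|\nabla u|^2+\sum_n(1+|n|)|u_n|^2.$$
Consider solutions $u_\delta$ with bounded norms, whose sources converge in $H^{-1/2}$ and whose parameters $\mu$ converge. Along a subsequence, they converge weakly in $H^1$ on the union of islands and bridges, and their traces converge weakly in $H^{1/2}$. The limit is constant on each island.

Test (5.3) with Lipschitz functions which are constant on the islands. Their restrictions and traces are dense among the test functions of the limit problem, and the region $\gamma=\delta$ contributes $O(\sqrt\delta)$. Hence the limit solves the model problem.

Next test with $u_\delta$ itself. By (5.1), $\|u_\delta\|_\delta^2$ equals $\operatorname{Re}\langle F,u_\delta\rangle$ plus terms which are continuous under the above weak convergence. So $\|u_\delta\|_\delta$ tends to the corresponding norm of the limit.

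Suppose that $\|u_\delta\|_\delta=1$ and the sources tend to zero. The limit would then be a non-zero solution of the homogeneous model problem, which is impossible. Thus (5.3) is uniquely solvable for small $\delta$, with uniform bounds. The traces and the energies converge, uniformly in $\mu$ and in $F$ from compact subsets of $H^{-1/2}$.

By (5.2), the map $y^-\mapsto F$ is compact from every Sobolev space to $H^{-1/2}$. Together with (5.4), this shows that the scattering matrices converge in $C^q$.

Fix a small $\delta$. Approximate $\gamma$ and $\varkappa$, boundedly and almost everywhere, by smooth functions equal to $1$ and $-1$ near $\partial\mathbb B$, keeping $\gamma$ bounded below. We use a cutoff and a mollifier independent of $\mu$. The same compactness argument applies to this limit.

We obtain real potentials $v_{N,\mu}\in C_c^\infty$, continuous in $\mu$, which satisfy the first estimate in (4.1). Moreover,
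$$\int_{\mathbb B}\gamma|\nabla u|^2+\|u\|^2_{H^{1/2}(\partial\mathbb B)}\quad\text{is moderate for }\|y^-\|\le1.\tag{5.9}$$

### 5.5. Estimate of the flux

Let $\psi=\sqrt\gamma\,u$ and $\psi'=\sqrt\gamma\,u'$ be real solutions with smooth far fields $a,a'$ of norm $1$. By (2.5), it suffices to show that the oscillation of $\Omega=\Omega(x)(a,a')$ over the plane is moderate.

*The region $r\ge2N$.* Outside $\mathbb B$ write $\psi=\psi^0+\psi^s$, where $\psi^0=\sum y^-_nJ_n(r)e^{in\theta}$ and $\psi^s$ is outgoing. Do the same for $\psi'$.

The primitive (2.4) for two plane waves $e^{ik(t)x}$ and $e^{ik(s)x}$ is
$$-\tan\tfrac{t-s}2\;e^{i(k(t)+k(s))x}.$$
The Hilbert transform is bounded on $L^2(\mathbb T)$. So the contribution of the two free parts to $\Omega$ is bounded uniformly in $x$ and $N$.

By (5.1), applied for radii in $[N,2N]$, we have $|H_n(2N)|\le2^{-|n|/2}|H_n(N)|$ for high $n$. Combine this with (5.9) and the monotonicity of $r|H_n(r)|^2$. It follows that $\sqrt r\,\psi^s$ and $\sqrt r\,\partial_r\psi^s$ are moderate in $C^1(\mathbb T)$, uniformly for $r\ge2N$.

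Next, $|J_n(r)|+|J_n'(r)|\lesssim r^{-1/2}$ for $|n|\le r/2$, and $\sum J_n(r)^2=1$. Hence $\sqrt r\,\psi^0$ and $\sqrt r\,\partial_r\psi^0$ are bounded in $H^{-1}(\mathbb T)$. More precisely, they are bounded as functionals on functions whose Fourier coefficients are $O((1+|n|)^{-1})$, since
$$\sum_n r\big(J_n(r)^2+J'_n(r)^2\big)(1+|n|)^{-2}\lesssim1.$$
This class includes the restrictions of $C^1$ functions to arcs. So the remaining part of $\Omega$ has moderate oscillation on each circle $r\ge2N$. The radial derivative of its mean over the circle is a moderate multiple of $r^{-2}$, as one sees by putting the angular derivative on the outgoing factor. Thus the oscillation of $\Omega$ in $r\ge2N$ is moderate.

*The disc $r<2N$.* By (5.9) and Green's formula in the annulus $N<r<2N$, the energies $\int\gamma|\nabla u|^2$ and $\int\gamma|\nabla u'|^2$ over this disc are moderate. By (2.4),
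$$\operatorname{div}(\gamma^{-1}\nabla\Omega)=2\det(\nabla u,\nabla u').$$
The solution of the homogeneous equation with the boundary values of $\Omega$ obeys the maximum principle. It remains to estimate $\int\mathcal G\,du\wedge du'$, where $\mathcal G>0$ is the Dirichlet Green function of $-\operatorname{div}\gamma^{-1}\nabla$ with an arbitrary pole.

For almost every $s>0$, the set $\{\mathcal G=s\}$ is a finite union of smooth closed curves, and $\oint_{\mathcal G=s}\gamma^{-1}|\nabla\mathcal G|=1$. By Stokes' formula and the Cauchy–Schwarz inequality,
$$\Big|\int_{\mathcal G>s}du\wedge du'\Big|\le\oint_{\mathcal G=s}|\nabla u|\oint_{\mathcal G=s}|\nabla u'|\le\Big(\oint_{\mathcal G=s}\frac{\gamma|\nabla u|^2}{|\nabla\mathcal G|}\Big)^{1/2}\Big(\oint_{\mathcal G=s}\frac{\gamma|\nabla u'|^2}{|\nabla\mathcal G|}\Big)^{1/2}.$$
Integrating in $s$ and using the co-area formula, we get
$$\Big|\int\mathcal G\,du\wedge du'\Big|\le\|\sqrt\gamma\,\nabla u\|_{L^2}\,\|\sqrt\gamma\,\nabla u'\|_{L^2}.$$
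The constant here does not depend on $\gamma$. The right-hand side is moderate, which proves the second estimate in (4.1). ∎

## 6. Proof of proposition 4.2

Take $\nu$ and $Z=\{\theta_1,\dots,\theta_p\}\subset(0,\pi)$ from lemma 2.1, and put $q=6\nu+1$. For matrix functions $\alpha(\theta)$ of size $2\times\rho$ and $\beta(\theta)$ of size $\rho\times2$, let $\alpha\beta$ denote the operator with kernel $\alpha(\theta)\beta(t)$.

### 6.1. Reduction to finite rank

The smooth kernel $m$ is a finite rank kernel up to a remainder which is small in $C^q$. Factoring $I$ plus this remainder, we obtain
$$M=L(I-\alpha\beta)U,\qquad L\in I+\mathcal K^q_-,\quad U\in I+\mathcal K_+^q,\quad\alpha,\beta\in C^q.\tag{6.1}$$
Put
$$D(\theta)=I-\int_0^\theta\beta\alpha.$$
Since $\chi_\theta L=\chi_\theta L\chi_\theta$ and $U\chi_\theta=\chi_\theta U\chi_\theta$, estimate (2.3) also holds for $I-\alpha\beta$. Apply it to $h=\chi_\theta\alpha y$, where $y\in\mathbb R^\rho$. We have $\chi_\theta(I-\alpha\beta)h=\chi_\theta\alpha D(\theta)y$ and $y=D(\theta)y+\int\beta h$. Hence
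$$\|D(\theta)^{-1}\|\lesssim\operatorname{dist}(\theta,Z)^{-\nu}.\tag{6.2}$$

**Lemma 6.1.** *Let $\alpha_0,\beta_0$ be within a small distance $\varepsilon$ of $\alpha,\beta$ in $C^q$, and put $D_0=I-\int_0^\theta\beta_0\alpha_0$. Suppose that $\alpha_0-\alpha$, $\beta_0-\beta$ and $D_0-D$ vanish on $Z$, together with their derivatives of order less than $q$. Then*
$$(I+t_-)(I-\alpha_0\beta_0)=(I-\alpha\beta)(I+t_+)\tag{6.3}$$
*for some $t_\pm\in\mathcal K^2_\pm$ of norm $O(\varepsilon)$. If the three differences vanish near $Z$, then $t_\pm\in\mathcal K_\pm^q$.*

*Proof.* The three differences are $O(\varepsilon\operatorname{dist}(\theta,Z)^q)$. In particular, (6.2) also holds for $D_0$. Put
$$e=\alpha_0D_0^{-1}-\alpha D^{-1},\qquad j(\theta)=\int_0^\theta D^{-1}\beta e,\qquad\xi=e-\alpha j,\qquad\eta=D^{-1}(\beta_0-\beta)+j\beta_0.$$
Each term of $e$, of $j'$ and of $D^{-1}(\beta_0-\beta)$ can be written with one of the three differences and at most three inverse matrices. Each differentiation costs at most a factor $\operatorname{dist}(\theta,Z)^{-\nu}$. Since $q>6\nu$, the functions $\xi,\eta$ are $C^2$, with norms $O(\varepsilon)$. They are $C^q$ if the differences vanish near $Z$. Define
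$$\kappa=\alpha\eta+\xi\beta_0,\qquad t_-=\kappa_-,\qquad t_+=-\kappa_+.$$

Off $Z$, put $Y=D^{-1}+j$. Then
$$Y'=D^{-1}\beta\alpha_0D_0^{-1},\qquad\xi=\alpha_0D_0^{-1}-\alpha Y,\qquad\eta=Y\beta_0-D^{-1}\beta.$$
It follows that $(DY)'=\beta\xi$ and $(YD_0)'=-\eta\alpha_0$. Both $DY$ and $YD_0$ extend continuously across $Z$ and equal $I$ at $0$. Therefore
$$(I+t_-)\alpha_0=\alpha_0+\alpha(I-YD_0)+\xi(I-D_0)=\alpha+\xi,$$
$$\beta(I+t_+)=\beta-(I-D)\eta-(DY-I)\beta_0=\beta_0-\eta.$$
The difference of the two sides of (6.3) is thus $\kappa-\xi\beta_0-\alpha\eta=0$. ∎

We may assume that the rows of $\beta$ are linearly independent on each component of $(0,\pi)\setminus Z$. To achieve this, add to $\beta$ a small function $\delta\beta\in C_c^\infty((0,\pi)\setminus Z)$ such that $\int\delta\beta\,\alpha=0$ on each component. These are finitely many linear conditions, so the rows of $\delta\beta$ can be taken independent modulo those of $\beta$ on each component. Lemma 6.1 then absorbs the change into $L$ and $U$.

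### 6.2. The matching conditions

Let $M'$ be close to $M$ in $I+\mathcal K^q$, and let $\alpha',\beta'$ be close to $\alpha,\beta$ in $C^q$. Factor
$$L^{-1}M'U^{-1}+\alpha'\beta'=L'U',$$
and put $\alpha_0=L'^{-1}\alpha'$ and $\beta_0=\beta'U'^{-1}$. Then
$$M'=LL'(I-\alpha_0\beta_0)U'U.\tag{6.4}$$
Let $\mathcal I(M',\alpha',\beta')$ be the finite list consisting of the jets of order less than $q$ of $\alpha_0$ and $\beta_0$ at the points $\theta_k$, and of the matrices $\int_0^{\theta_k}\beta_0\alpha_0$. This is a smooth map. If
$$\mathcal I(M',\alpha',\beta')=\mathcal I(M,\alpha,\beta),\tag{6.5}$$
then lemma 6.1 and (6.4) give $T_-M'=MT_+$, with
$$T_-=L(I+t_-)L'^{-1}L^{-1},\qquad T_+=U^{-1}(I+t_+)U'U.\tag{6.6}$$

We must solve (6.5) using only those variations of $M$ which come from $\mathcal A$. Call a kernel $\kappa$ *skew* if $\kappa^\dagger=-\kappa$.

**Lemma 6.2.** *The differential of $\mathcal I$ at $(M,\alpha,\beta)$ is surjective on the variations $(M\kappa,\delta\alpha,\delta\beta)$ in which $\kappa\in C_c^\infty((0,\pi)^2)$ is skew.*

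*Proof.* For an arbitrary variation, put $R=L^{-1}\delta M\,U^{-1}+\delta\alpha\,\beta+\alpha\,\delta\beta$. Then
$$\delta\alpha_0=\delta\alpha-R_-\alpha,\qquad\delta\beta_0=\delta\beta-\beta R_+.\tag{6.7}$$
Choosing $\delta M$ so that $R=0$ makes $\delta\alpha_0$ and $\delta\beta_0$ arbitrary. By the independence of the rows of $\beta$, the full differential of $\mathcal I$ is therefore surjective.

Take a covector which annihilates the images of the variations in the statement. Its composition with $d\mathcal I$ depends only on $\delta M$; call it $\ell(\delta M)$. It suffices to prove that $\ell=0$.

First,
$$\ell(t_-M)=\ell(Mt_+)=0\qquad\text{for all }t_\pm\in\mathcal K_\pm^q.\tag{6.8}$$
Indeed, for $\delta M=t_-M$ take $\delta\alpha=L^{-1}t_-L\alpha$ and $\delta\beta=0$. Then $R=L^{-1}t_-L$, and both variations (6.7) vanish. The case of $Mt_+$ is symmetric.

Next let $\kappa\in\mathcal K^q$ have compact support in the open square. Take a smooth cutoff $\varphi$ equal to $1$ near $0$, and write
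$$\kappa=\kappa_++\kappa^\epsilon+\sigma,\qquad\kappa^\epsilon(\theta,t)=\kappa_-(\theta,t)\,\varphi\big((\theta-t)/\epsilon\big).$$
The kernel $\sigma$ is compactly supported in the open lower triangle. So $\sigma^\dagger$ is upper, and $\sigma-\sigma^\dagger$ is a $C^q$ limit of skew kernels in $C_c^\infty$. Thus $\ell(M\sigma)=0$. By (6.8),
$$\ell(M\kappa)=\ell(M\kappa^\epsilon)=\ell(M\kappa^\epsilon-\kappa^\epsilon M)=\ell(m\kappa^\epsilon-\kappa^\epsilon m).$$
The kernel of $\kappa^\epsilon m$ is
$$\int_{s>0}\kappa_-(\theta,\theta-s)\,\varphi(s/\epsilon)\,m(\theta-s,t)\,ds.$$
It is $O(\epsilon)$ in $C^q$, because no derivative falls on $\varphi$. The same holds for $m\kappa^\epsilon$. Hence $\ell(M\kappa)=0$.

Finally, let $\kappa\in\mathcal K^q$ be arbitrary. By (6.7), computing $\ell(M\kappa)$ requires derivatives of $\kappa$ in either variable only near $Z$. Near $0$ and $\pi$, that variable is only integrated against bounded functions. Cutting $\kappa$ off within distance $\epsilon$ of $0$ and $\pi$, in each variable, therefore changes $\ell(M\kappa)$ by $O(\epsilon)$. Thus $\ell$ vanishes on $M\mathcal K^q=\mathcal K^q$. ∎

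### 6.3. Final part of the proof

Let $Q$ be a symmetric operator on $\mathcal H$ with kernel in $C_c^\infty((0,\pi)^2)$, extended by zero to $L^2(\mathbb T)$. Let $\Theta_Q$ be the complex-linear operator which equals $\frac12(I+SC)Q$ on $\mathcal L$. It is self-adjoint, has a smooth kernel, and commutes with $SC$. Hence $e^{2i\Theta_Q}S$ belongs to $\mathcal A$, and its space of real far fields is $e^{i\Theta_Q}\mathcal L$.

For $a,a'\in\mathcal L$ with restrictions $h,h'$, the first variation of the transfer operator satisfies
$$\omega(Mh',\delta M\,h)=-\operatorname{Im}\int_{\mathbb T}\overline{a'}\;i\Theta_Qa=-(h',Qh).$$
That is, $\delta M=MJQ$. Every skew kernel in $C_c^\infty((0,\pi)^2)$ has the form $JQ$.

By lemma 6.2, we can choose $Q(\mu)$, $\delta\alpha(\mu)$ and $\delta\beta(\mu)$, linear in a finite-dimensional parameter $\mu$, such that the induced differential $A$ of $\mathcal I$ is bijective. Put $S^\mu=e^{2i\Theta_{Q(\mu)}}S$.

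Let $\widetilde S^\mu$ be as in the proposition, with transfer operator $\widetilde M^\mu$. The function
$$\Phi(\mu)=\mathcal I\big(\widetilde M^\mu,\alpha+\delta\alpha(\mu),\beta+\delta\beta(\mu)\big)-\mathcal I(M,\alpha,\beta)$$
is continuous and equals $A\mu+O(|\mu|^2+\varepsilon)$. If $C_1$ is large and $\varepsilon$ is small, the map $\mu\mapsto\mu-A^{-1}\Phi(\mu)$ sends the ball $|\mu|\le C_1\varepsilon$ into itself. Brouwer's theorem gives a solution of (6.5), and the operators (6.6) are then $I+O(\varepsilon)$ in $\mathcal K^2$. If $Z$ is empty, there is nothing to match and no parameter is needed. ∎

## 7. Proof of proposition 4.3

For $h\in\mathcal H$, let $\Psi(x)h$ be the value at $x$ of the real solution for $\tilde v$ whose far field restricts to $h$. We treat $\Psi(x)$ as a row vector, which is smooth in $x$. By (4.3), $B\in\mathcal K^2$ and $B^T=-B$. Put
$$A(x)=(I+B\Omega(x))^{-1},\qquad\Gamma=AB=B-B\Omega AB.$$
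These operators are smooth in $x$ and uniformly bounded, and $\Gamma^T=-\Gamma$. Define
$$v=\tilde v+4\,\Psi_{x_1}\Gamma\,\Psi_{x_2}^T+2\,|\Psi\,\Gamma\,\nabla\Psi^T|^2.\tag{7.1}$$
This is a smooth real function.

### 7.1. The dressed solutions

We claim that $\Psi A$ solves (1.1) with the potential (7.1). Let $\partial,\bar\partial$ be the Cauchy–Riemann operators, and put $w=\Psi\Gamma\,\partial\Psi^T$. By (2.4),
$$\partial\Omega=i(\Psi^T\partial\Psi-\partial\Psi^T\Psi).$$
Also $dA=-\Gamma\,d\Omega\,A$, $d\Gamma=-\Gamma\,d\Omega\,\Gamma$ and $\Psi\Gamma\Psi^T=0$. These identities give
$$\partial(\Psi A)=\partial\Psi\,A+iw\,\Psi A,\qquad\bar\partial(\Psi A)=\bar\partial\Psi\,A-i\bar w\,\Psi A.$$
With $\zeta=-i\,\partial\Psi\,\Gamma\,\bar\partial\Psi^T=\frac12\Psi_{x_1}\Gamma\Psi_{x_2}^T$, they also give
$$\bar\partial(\partial\Psi\,A)=\Big(\frac{\tilde v-1}4+\zeta\Big)\Psi A-iw\,\bar\partial\Psi\,A,\qquad i\,\bar\partial w=\zeta+|w|^2.$$
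Consequently
$$\Delta(\Psi A)=(\tilde v-1+8\zeta+8|w|^2)\,\Psi A=(v-1)\,\Psi A,$$
as claimed.

### 7.2. Decay of the potential

In this subsection the constants may depend on $\tilde v$. Put $\partial_\tau=r^{-1}\partial_\theta$. Uniformly in $\theta$, van der Corput's lemma and an integration by parts give
$$\Big|\int_0^\pi e^{\pm ir\cos(t-\theta)}\varphi\,dt\Big|\lesssim\frac{\|\varphi\|_{BV}}{\sqrt r},\qquad\Big|\partial_\tau\int_0^\pi e^{\pm ir\cos(t-\theta)}\varphi\,dt\Big|\lesssim\frac{\|\varphi\|_{BV}}r.\tag{7.2}$$
We use the representation of solutions through $\psi^+$ from subsection 2.1, and the smoothness of the kernel of $\widetilde M-I$. As an element of $\mathcal H$,
$$\Psi(x)=\Psi^0+\varrho,\qquad\Psi^0(t)=(2\pi)^{-1/2}e^{-ir\cos(t-\theta)},$$
where $\varrho$ and $\partial_r\varrho$ are $O(r^{-1/2})$, and $\partial_\tau\varrho=O(r^{-1})$, uniformly in $t$. By (7.2),
$$\|\Psi B\|+\|\partial_r\Psi\,B\|\lesssim r^{-1/2},\qquad\|\partial_\tau\Psi\,B\|\lesssim r^{-1}.\tag{7.3}$$
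By antisymmetry, the middle term of (7.1) equals $4\,\partial_r\Psi\,\Gamma\,\partial_\tau\Psi^T$. Using $\Gamma=B-B\Omega AB$ and (7.3), we see that $v=O(r^{-3/2})$ will follow from
$$(\partial_r\Psi^0,B\,\partial_\tau\Psi^0)=O(r^{-3/2}),\qquad(\Psi^0,B\,\partial_r\Psi^0)=O(r^{-1}\log r).\tag{7.4}$$

For the first estimate, note that $\partial_\tau\Psi^0=-r^{-1}\partial_t\Psi^0$. Integration by parts gives
$$(B\,\partial_\tau\Psi^0)(t)=r^{-1}\big([B](t)\Psi^0(t)+\varphi(t)\big),\qquad[B](t)=B(t,t+0)-B(t,t-0),$$
where $\varphi$ is bounded in $BV$. By (7.2), the term with $\varphi$ contributes $O(r^{-3/2})$. The matrix $[B](t)$ is symmetric, because $B$ is antisymmetric. Therefore
$$\partial_r\Psi^0\cdot[B]\Psi^0=\tfrac12\,\partial_r\big(\Psi^0\cdot[B]\Psi^0\big).$$
The non-oscillating part of $\Psi^0\cdot[B]\Psi^0$ does not depend on $r$. Only the phases $\pm2r\cos(t-\theta)$ remain after differentiation, and (7.2) applies again.

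The second expression in (7.4) is a double integral with kernel $B(t,s)$. The set $|\sin(s-\theta)|<r^{-1/2}$ has measure $O(r^{-1/2})$, so by (7.2) in the variable $t$ it contributes $O(r^{-1})$. On its complement, integrate by parts in $s$. The jump of $B$ contributes at most a constant times
$$\int_{|\sin(t-\theta)|\ge r^{-1/2}}\frac{dt}{r\,|\sin(t-\theta)|}=O(r^{-1}\log r).$$
All other terms are $O(r^{-1})$, again by (7.2) in $t$. This proves (7.4).

### 7.3. The far field

Let $h\in\mathcal H$ be continuous, and put $h'=T_+^{-1}h$. Consider the real solution
$$\psi=\Psi Ah'=\Psi h'-(\Psi B)\,\Omega Ah'.$$
Fix $\theta\ne0,\pi$ and let $r\to\infty$. By (2.5), $\Omega(x)\to\Omega_\infty(\theta)$ weakly. Since $B$ is compact, $B\Omega(x)$ converges strongly, and so does $A(x)$. Hence
$$\Omega(x)A(x)h'\to\Omega_\infty(\theta)h^\theta\ \text{ weakly},\qquad h^\theta:=(I+B\Omega_\infty(\theta))^{-1}h'.$$
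Apply stationary phase to the columns of $B$, with the uniform bound (7.2). This shows that $\sqrt r\,\Psi(x)B$ differs by $o(1)$, in norm, from its far field expression.

By dominated convergence in $\theta$, the function $\psi$ has an asymptotic form (2.1). Its far field in the direction $\theta$ is the value at $\theta$ of the far field for $\tilde v$ which restricts to $h^\theta$. We now compute this value. Write $K=T_+^{-1}(T_+^{-1})^\dagger$, so that $B=(K-I)J$.

For $0<\theta<\pi$ we have $\Omega_\infty(\theta)=-J(I-\chi_\theta)$. Hence $I+B\Omega_\infty(\theta)=\chi_\theta+K(I-\chi_\theta)$, and
$$h=T_+\chi_\theta h^\theta+(T_+^{-1})^\dagger(I-\chi_\theta)h^\theta.$$
The kernel of $T_+-I$ is upper, and that of $(T_+^{-1})^\dagger-I$ is lower. So both integral terms vanish at the point $\theta$, and
$$h^\theta(\theta)=h(\theta).\tag{7.5}$$

For $\theta=\pi+t$ with $0<t<\pi$, we have $\Omega_\infty(\theta)=-J\widetilde M^{-1}\chi_t\widetilde M$. By (4.2) and $MM^\dagger=\widetilde M\widetilde M^\dagger=I$,
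$$\widetilde MK\widetilde M^{-1}=T_-^{-1}(T_-^{-1})^\dagger,\qquad\widetilde Mh'=T_-^{-1}Mh.$$
Therefore
$$Mh=T_-(I-\chi_t)\widetilde Mh^\theta+(T_-^{-1})^\dagger\chi_t\widetilde Mh^\theta.$$
Both integral terms again vanish at the point $t$, so that
$$(\widetilde Mh^\theta)(t)=(Mh)(t).\tag{7.6}$$

By (7.5) and (7.6), the far field of $\psi$ is the element $a$ of the prescribed space $\mathcal L$ which restricts to $h$. The potential $v$ satisfies (1.2), so (2.1) gives $S(v)Ca=a=SCa$. These elements $a$ are dense in $\mathcal L$, and $L^2(\mathbb T)=\mathcal L\oplus i\mathcal L$. Hence $S(v)=S$. ∎
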